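\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\NC}{\textsf{NC}}
\newcommand{\RNC}{\textsf{RNC}}
\newcommand{\QRNC}{\textsf{Quasi-RNC}}
\newcommand{\PRAM}{\textsf{PRAM}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\DeclareMathOperator{\PM}{pm}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Sampling Planar Perfect Matchings in Parallel}
\author{Claude}
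\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The perfect matchings of a planar graph can be counted in \NC{}, but the best
published parallel algorithm for sampling one takes time
$\widetilde O(n^{1/4})$. We show that polylogarithmic time suffices on
$n^{O(\log n)}$ processors, so the problem is in \QRNC{}. The graph may be
non-bipartite and arbitrarily weighted. In particular, the result covers planar
Ising spin glasses at every temperature.

Planarity is used only for counting. In an arbitrary graph, our sampler needs
one estimate of a ratio of matching counts per vertex, and the estimates may be
off by quasi-polynomial factors. It follows that sampling and approximately
counting weighted perfect matchings are equivalent in \QRNC{} on every class of
graphs closed under vertex deletion.
\end{abstract}

\section{Introduction}
\label{sec:intro}

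A sequential algorithm that counts a self-reducible family can also sample from
it \cite{JVV86}. It fixes the coordinates of the sample one by one and obtains
each conditional probability by counting. Every step depends on the earlier
ones, so this argument does not turn a parallel counting algorithm into a
parallel sampler. The difficulty goes back to Mulmuley, Vazirani and Vazirani
\cite{MVV87}, who found a perfect matching in \RNC{} and asked whether a random
one can be generated in parallel as well.

Anari, Hu, Saberi and Schild \cite{AHSS21} listed the classical families that
are counted by determinants, and hence in \NC{} \cite{Csa76}. They asked which
of these can be sampled in polylogarithmic time. The list now stands as follows.
\begin{itemize}
\item Spanning trees and arborescences can be sampled in \RNC{} \cite{AHSS21}.
\item Determinantal point processes, which include volume sampling and bases of
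regular matroids, can be sampled in \RNC{} \cite{AHLVXY23}.
\item Eulerian tours of digraphs were placed first in \QRNC{} \cite{AHLVXY23}
and then in \RNC{} \cite{ACV24}.
\item For planar perfect matchings, which also encode non-intersecting paths in
planar lattices, the parallel time went from $\widetilde O(n^{1/2})$
\cite{ABTV23} to $\widetilde O(n^{1/3})$ \cite{AGR24} to
$\widetilde O(n^{1/4})$ \cite{ABC25}.
\end{itemize}

Both general methods behind this progress meet an obstacle at the last item.
The samplers of \cite{AHLVXY23,ACV24} need the covariance matrix of the
coordinates to have small norm. On an even cycle of length $n$, one edge
determines the whole matching, and the norm is $\Theta(n)$. The reductions of
\cite{AGR24,ABC25} use counting as an oracle for conditional marginals, and in
that model some distributions require $\widetilde\Omega(n^{1/3})$ rounds
\cite{AGR24}.

In this paper we bring the time for planar perfect matchings down to
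polylogarithmic. Let $G$ be a graph with positive rational edge weights $w$ that
has a perfect matching. Its \emph{matching distribution} is
\[
\Pr[M]=\frac{1}{\PM(G)}\prod_{e\in M}w(e),
\]
where $M$ ranges over perfect matchings and $\PM(G)$ is their total weight.
Throughout, $N$ is the bit length of the input and $\epsilon\in(0,1/2)$.

\begin{theorem}\label{thm:planar}
There is a randomized parallel algorithm that takes a weighted planar graph and
samples from its matching distribution within total variation distance
$\epsilon$. It runs in time $\polylog(N/\epsilon)$ on
$N^{O(\log N)}\epsilon^{-O(1)}$ processors.
\end{theorem}

The number of processors is quasi-polynomial, whereas the slower samplers cited
above use polynomially many. Thus we answer the question of \cite{AHSS21} for
\QRNC{}, and we do not prove membership in \RNC{}.

Fisher's local construction \cite{Fis66} turns the cuts of a planar graph into
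the perfect matchings of another planar graph. So Theorem~\ref{thm:planar} also
samples the planar Ising model without external field, with couplings of any
sign and strength.

Theorem~\ref{thm:planar} is a special case of a reduction from sampling to
counting that holds in all graphs. For a vertex $v$, let
\[
\rho_v=\sum_{u\ne v}\frac{\PM(G-u-v)}{\PM(G)}.
\]
This is positive, as one sees by taking $u$ to be the partner of $v$ in a
perfect matching.

\begin{theorem}\label{thm:general}
There is a randomized parallel algorithm that takes any weighted graph $G$ with
a perfect matching, a number $K\ge1$, and rational estimates
$\hat\rho_v\in[\rho_v/K,\,K\rho_v]$ for all vertices $v$. It samples from the
matching distribution within total variation distance $\epsilon$, in time
$\polylog(NK/\epsilon)$ on $(NK)^{O(\log N)}\epsilon^{-O(1)}$ processors.
\end{theorem}

\begin{corollary}\label{cor:equiv}
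For weighted graphs from any class closed under vertex deletion, if one of the
following tasks is in \QRNC{}, then all three are:
\begin{enumerate}
\item[(i)] approximating $\PM(G)$ within a factor $2^{\polylog N}$;
\item[(ii)] sampling from the matching distribution within distance $\epsilon$;
\item[(iii)] approximating $\PM(G)$ within a factor $1+\epsilon$.
\end{enumerate}
\end{corollary}

For an arbitrary unweighted graph, the estimates can be computed in randomized
polynomial time by the recent approximation scheme of \cite{Ope26}. After this
one sequential computation, each further sample takes polylogarithmic time.

\subsection{Related Work and Techniques}

A perfect matching of a planar graph can be found in \NC{} \cite{AV20}. Teng
\cite{Ten95} gave evidence that the standard Markov chains for perfect matchings
cannot be simulated in \NC{}. There are parallel samplers for matchings of
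unrestricted size at a fixed activity \cite{MY26}, and for the ferromagnetic
Ising model in a nonzero field \cite{CLYZ25}. In those models a vertex may
violate its degree or parity constraint at a fixed price. Here no violations are
allowed.

Our basic operation is a \emph{crossover}, which exchanges the cycles of the
symmetric difference between two samples. The operation is old. Rabinovich,
Sinclair and Wigderson \cite{RSW92} studied such dynamics on populations of
matchings, and Houdayer's move \cite{Hou01} is its counterpart for spin glasses.
Caputo and Sinclair \cite{CS18} studied entropy decay under recombination. The
weight-preserving exchange behind it is the one in the analysis of Jerrum and
Sinclair \cite{JS89}. Giving a price to odd vertices and varying it gradually
comes from their work on the Ising model \cite{JS93}.

Our first ingredient is an entropy inequality for the crossover of two samples
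whose prices differ by a \emph{constant} factor (Theorem~\ref{thm:crossover}).
The two distributions can be almost disjoint, so importance sampling between
them is useless. The inequality nevertheless lets us change the price by a
polynomial factor in $O(\log N)$ steps. Its proof uses a discrete, entropic
analog of the stability of martingale estimates under a change of measure, for
which see \cite{Kaz94}.

A polynomial factor is not enough by itself, since configurations with
violations can outweigh valid ones exponentially. In bipartite graphs, Jerrum,
Sinclair and Vigoda \cite{JSV04} compensate with weights that depend on the
unmatched vertices. Blossoms defeat that approach in general graphs
\cite{SVW18}. The sequential algorithm of OpenAI \cite{Ope26}, simplified in
\cite{LM26}, overcomes blossoms using cycle exchanges and a hierarchy of
threshold components. Its guarantee is a polynomial mixing time.

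Our second ingredient is a tree of separators, each of which can be relaxed by a
polynomial change of price. We read it off the level sets of the partition
functions with one violation. This is a counting version of the way Seb\H{o}
\cite{Seb90} obtains optimal cut packings from distances, and Cygan, Gabow and
Sankowski \cite{CGS15} obtain blossoms from optimal near-perfect matchings. We
prove all the properties that we need.

\subsection{Overview of the Algorithm}

We first replace perfect matchings by edge sets with prescribed degree parities.
Using the estimates $\hat\rho_v$, we rescale and subdivide the edges so that the
vertices fall into layers. The layers split into \emph{bags}, which are arranged
in a tree, and edges only join adjacent bags. The key property is that violating
the parity at two vertices of the \emph{same} bag increases the partition
function by at most a polynomial factor. For vertices in distant bags the gain
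can be exponential.

Now choose a central bag, and allow violations in it at a price of $\eta$ each.
When $\eta=1$, the parts of the graph separated by the bag are independent, and
we sample them recursively. When $\eta$ is inverse polynomial, there is no
violation with probability at least $1/2$. We connect these two values by a
ladder of $O(\log N)$ prices. A sample on one rung is improved by crossing it
with a sample from the previous rung.

There are $O(\log N)$ levels of separators, so the ladders have total length
$O(\log^2N)$. All rungs advance simultaneously, and the error is small after
$t=O(\log^2N+\log(1/\epsilon))$ rounds. Each crossover consumes two independent
samples, which is why we use about $2^t$ processors.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Graph Theory Notations}

Graphs have no loops but may have parallel edges. For an edge set $F$, let
$w(F)=\prod_{e\in F}w(e)$, and let $\partial F$ be the set of vertices of odd
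degree in $F$. We write $\sd$ for symmetric difference and $B+v$ for
$B\sd\{v\}$.

\begin{definition}
For a vertex set $B$, a \emph{$B$-join} is an edge set $F$ with $\partial F=B$.
Let $Z(B)$ be the total weight of all $B$-joins. When $Z(B)>0$, the
\emph{$B$-join distribution} gives $F$ probability $w(F)/Z(B)$.
\end{definition}

In a connected graph, $Z(B)>0$ exactly when $|B|$ is even. We use two standard
inequalities.

\begin{lemma}\label{lem:exchange}
Let $B,B'$ be vertex sets.
\begin{enumerate}
\item[(a)] If $e=uv$ is an edge with $w(e)\le1$, then
$w(e)\,Z(B+u+v)\le Z(B)$.
\item[(b)] If $u\in B\sd B'$, then
\[
Z(B)Z(B')\le\sum_{v\in (B\sd B')\setminus\{u\}}Z(B+u+v)\,Z(B'+u+v).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The map $F\mapsto F\sd\{e\}$ is a bijection from $(B+u+v)$-joins to $B$-joins.
It multiplies weights by $w(e)$ or $1/w(e)$, which proves (a).

For (b), let $X$ be a $B$-join and $Y$ a $B'$-join. Since
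$\partial(X\sd Y)=B\sd B'$, the set $X\sd Y$ contains a simple path $C$ from $u$
to another vertex $v\in B\sd B'$. Choose $C$ by a rule that depends only on
$X\sd Y$. The map $(X,Y)\mapsto(X\sd C,Y\sd C)$ preserves $X\sd Y$, so it is
injective. It also preserves $w(X)w(Y)$.
\end{proof}

\subsection{Relative Entropy}

Logarithms are natural unless a base is shown. For distributions on a finite
set,
\[
\KL{\nu}{\mu}=\sum_x\mu(x)\,\Phi\!\left(\frac{\nu(x)}{\mu(x)}\right),
\qquad \Phi(a)=a\log a-a+1 .
\]
We use the chain rule, convexity, additivity on products, the data processing
inequality, and Pinsker's inequality
$d_{\mathrm{TV}}(\nu,\mu)\le\sqrt{\KL{\nu}{\mu}/2}$. We also use
\begin{equation}\label{eq:phi}
(\sqrt a-1)^2\le\Phi(a)\le(a-1)^2 .
\end{equation}
The lower bound holds because
$\Phi(a)-(\sqrt a-1)^2=2\sqrt a\,\Phi(\sqrt a)\ge0$. The upper bound follows
from $\log a\le a-1$.

\subsection{Parallel Algorithms}

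We work in the \PRAM{} model with random bits. An algorithm is in \QRNC{} if it
takes time $\polylog(N/\epsilon)$ on $2^{\polylog(N/\epsilon)}$ processors.
Randomized approximations are required to be correct with probability at least
$3/4$. We freely use \NC{} algorithms for rational arithmetic, prefix sums,
connected components and elementary computations on trees \cite{JaJ92}. The only
fact about planar graphs that we need is the following.

\begin{theorem}[\cite{Kas67,Csa76,Vaz89}]\label{thm:fkt}
For a planar graph $G$ with positive rational weights, $\PM(G)$ can be computed
in \NC{}.
\end{theorem}

\section{Reduction to Layered Graphs}
\label{sec:reduction}

Joins are more convenient than matchings because any edge can be added or
removed at the cost of changing two parities. We reduce to joins in a graph
where the effect of moving one odd vertex is known approximately.

\begin{definition}
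A \emph{layered instance} consists of a connected graph $H$, a vertex set $O$ of
odd size, a root vertex $r$, and heights $h:V(H)\to\mathbb Z_{\ge0}$. Every edge
must join two consecutive heights and have weight in $[1/8,1/2]$. We write
\[
T=O+r,\qquad Z_v=Z(O+v),\qquad Z_{abc}=Z(O+a+b+c).
\]
The \emph{distortion} of the instance is
\[
R=\max_{u,v\in V(H)}\frac{2^{h(u)}Z_u}{2^{h(v)}Z_v}.
\]
\end{definition}

Algorithm~\ref{alg:reduction} builds a layered instance from the input of
Theorem~\ref{thm:general}. This is the only place where the estimates are used.

\begin{algorithm}[ht]
\caption{Reduction to a layered instance}\label{alg:reduction}
Form $G^+$ by joining a new vertex $r$ to all of $V(G)$ with edges of weight
$1$\;
$\hat\rho_r\gets1$ and $O\gets V(G^+)$\;
Let $b\ge2$ be the least power of two with
$w(uv)\hat\rho_u\hat\rho_v\in[1/b,b]$ for all edges $uv$ of $G^+$\;
$\lambda\gets(2b^2)^{-|E(G^+)|}$\;
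\For{each edge $e=uv$ of $G^+$ \textup{\textbf{in parallel}}}{
  $w'(e)\gets\lambda\,w(e)\hat\rho_u\hat\rho_v$\;
  Find the integer $j\ge1$ with $4^{-j-1}<w'(e)\le4^{-j}$\;
  Replace $e$ by a path of $2j$ edges whose vertices have heights
  $0,1,\dots,j,\dots,1,0$\;
  Give one edge of the path weight $2^{2j-1}w'(e)$ and the others weight
  $1/2$\;
}
\Return{the resulting graph $H$, together with $O$, $r$ and the heights}\;
\end{algorithm}

Here $w'(e)\le\lambda b\le1/4$, so $j\ge1$. Also $j\le\poly(N)$. The algorithm
is therefore in \NC{}, and its output is a layered instance of size $\poly(N)$.
For $v\in V(G^+)$, the $(O+v)$-joins of $H$ are exactly the subdivided
$(O+v)$-joins of $(G^+,w')$, with the same weights. We identify the two.

\begin{proposition}\label{prop:reduction}
The instance has distortion at most $16K^2$. A sample from its $T$-join
distribution is a perfect matching of $G$ with probability at least $1/2$.
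Conditioned on this event, it follows the matching distribution of $G$.
\end{proposition}

\begin{proof}
Let $n=|V(G)|$, $g=|E(G^+)|$ and $\rho_r=1$. Under the original weights,
$\PM(G^+-v)=\rho_v\PM(G)$ for every $v\in V(G^+)$. Passing to $w'$ multiplies
the weight of every perfect matching of $G^+-v$ by
$\lambda^{n/2}\prod_{u\ne v}\hat\rho_u$. Their new total weight is therefore
$W_v=c\,\rho_v/\hat\rho_v$, where $c$ does not depend on $v$.

An $(O+v)$-join of $G^+$ has $n$ odd vertices. So it has at least $n/2$ edges,
with equality exactly when it is a perfect matching of $G^+-v$. The joins with
more edges have total weight at most
\[
2^gb^g\lambda^{n/2+1}=b^{-g}\lambda^{n/2}\le W_v .
\]
Hence $W_v\le Z_v\le2W_v$. Taking $v=r$ proves the claims about the $T$-join
distribution. We also get $c/K\le Z_v\le2cK$ for all $v\in V(G^+)$.

Let $s$ be an interior vertex of the path that replaces $uv$. Let $\alpha$ and
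$\beta$ be the weights of the subpaths from $s$ to $u$ and to $v$. An
$(O+s)$-join contains one of these subpaths and avoids the other, so
$Z_s\le\alpha Z_u+\beta Z_v$. Lemma~\ref{lem:exchange}(a), applied along each
subpath, gives $Z_s\ge\max\{\alpha Z_u,\beta Z_v\}$. By construction,
$2^{-h(s)}/4\le\max\{\alpha,\beta\}\le2^{-h(s)}$. Thus
$c/(4K)\le2^{h(s)}Z_s\le4cK$, and the distortion is at most $16K^2$.
\end{proof}

From now on we work with this instance, and $m=|V(H)|+|E(H)|$. We also fix one
$T$-join $F_0$, namely the subdivided star formed by the edges of $G^+$ at $r$.

\section{Bag Decomposition}
\label{sec:decomposition}

For each $j$ from $0$ to the maximum height, let $H_{\le j}$ be the subgraph
induced by the vertices of height at most $j$. We define a tree $\cT$ whose
\emph{nodes} are the pairs $x=(j,C)$, where $C$ is a component of $H_{\le j}$.
The parent of $(j,C)$ is $(j+1,C')$, where $C'$ contains $C$. The \emph{bag}
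$V_x$ consists of the vertices of $C$ of height exactly $j$. We call the edges
of $\cT$ \emph{links}.

The bags partition $V(H)$. They are nonempty, because $H$ is connected and its
edges join consecutive heights. Every edge of $H$ joins the bag of a node to the
bag of its parent. So $E(H)$ is partitioned into sets $E_f$, one for each link
$f$. All of this can be computed in \NC{}.

\subsection{Attaching Hubs}

A \emph{hub of strength $\eta$} at a node $x$ is a new vertex, not in $O$,
joined to each vertex of $V_x$ by an edge of weight $\eta$. It allows any even
number of vertices in $V_x$ to violate their parity, at a price of $\eta$ each.

For a set $A$ of nodes, let $H^A$ be $H$ with a separate hub of strength $1$ at
each node of $A$. Let $Z^A$ denote its partition functions. Let $R_A$ be the
distortion computed with $Z^A$, where the maximum is still taken over
$u,v\in V(H)$.

\begin{lemma}\label{lem:bag}
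If $s\ne s'$ lie in the same bag and $v\in V(H)$, then
$Z^A_{ss'v}\le16mR_A^2\,Z^A_v$.
\end{lemma}

\begin{proof}
We omit the superscript $A$. For vertices of $H$, not necessarily distinct,
define the symmetric function
\[
\tau(a,b,c)=\frac{Z_{abc}}{Z_aZ_bZ_c}.
\]
For any vertex $d$ we have
\begin{equation}\label{eq:tetra}
\tau(a,b,c)\le\tau(d,b,c)+\tau(a,d,c)+\tau(a,b,d).
\end{equation}
Indeed, if $d\in\{a,b,c\}$, then the left side appears on the right. Otherwise,
apply Lemma~\ref{lem:exchange}(b) with $B=O+a+b+c$, $B'=O+d$ and $u=d$. This
gives $Z_{abc}Z_d\le Z_{dbc}Z_a+Z_{adc}Z_b+Z_{abd}Z_c$, and we divide by
$Z_aZ_bZ_cZ_d$.

Choose $\theta$ so that $\theta\le2^{h(u)}Z_u\le\theta R_A$ for all
$u\in V(H)$. Let $j$ be the common height of $s$ and $s'$. If $ab$ is an edge of
$H_{\le j}$, then Lemma~\ref{lem:exchange}(a) gives, for every $c$,
\begin{equation}\label{eq:edge}
\tau(a,b,c)\le\frac{1}{w(ab)Z_aZ_b}\le\frac{8\cdot4^j}{\theta^2}.
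\end{equation}
By the definition of a bag, $H_{\le j}$ contains a path
$s=u_0,u_1,\dots,u_l=s'$ with $l\le m$. For $1\le i<l$, inequalities
\eqref{eq:tetra} and \eqref{eq:edge}, with $d=u_i$, give
\[
\tau(u_{i-1},s',v)\le\tau(u_i,s',v)+16\cdot4^j/\theta^2 .
\]
The last value $\tau(u_{l-1},s',v)$ is bounded by \eqref{eq:edge}. Hence
$\tau(s,s',v)\le16m4^j/\theta^2$. Multiplying by
$Z_sZ_{s'}Z_v\le\theta^2R_A^24^{-j}Z_v$ finishes the proof.
\end{proof}

It follows that a weak hub is rarely used, and that a strong hub cannot increase
the distortion too much.

\begin{lemma}\label{lem:hub}
Let $x\notin A$, and let $Z^{A,\eta}$ denote the partition functions of $H^A$
with an additional hub of strength $\eta$ at $x$.
\begin{enumerate}
\item[(a)] If $\eta^2\le1/(32m^3R_A^2)$, then
$Z^A_v\le Z^{A,\eta}_v\le2Z^A_v$ for all $v\in V(H)$.
\item[(b)] $R_{A\cup\{x\}}\le64m^3R_A^3$.
\end{enumerate}
\end{lemma}

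\begin{proof}
Let $B=O+v$, and let $a_i$ be the sum of $Z^A(B\sd S)$ over all
$S\subseteq V_x$ of size $2i$. Grouping joins by the edges they use at the new
hub gives $Z^{A,\eta}_v=\sum_{i\ge0}\eta^{2i}a_i$, where $a_0=Z^A_v$. For a
nonempty $S$, fix $s\in S$. Lemma~\ref{lem:exchange}(b) for the sets $B\sd S$
and $B$, together with Lemma~\ref{lem:bag}, gives
\[
Z^A(B\sd S)\le16mR_A^2\sum_{s'\in S\setminus\{s\}}
Z^A\bigl(B\sd(S\setminus\{s,s'\})\bigr).
\]
Summing over $S$ shows that $a_i\le16m^3R_A^2\,a_{i-1}$, which proves (a).

For (b), take $\eta^2=1/(32m^3R_A^2)$ and distinct $u,v\in V(H)$. Let $X$ be an
$(O+u)$-join, weighted with the new hub at strength $1$. Let $Y$ be an
$(O+v)$-join, weighted with the new hub at strength $\eta$. As in
Lemma~\ref{lem:exchange}, exchange a simple path from $u$ to $v$ in $X\sd Y$,
chosen as a function of $X\sd Y$. This map is injective. A simple path contains
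at most two edges of the new hub, so the product of the weights is multiplied by
at least $\eta^2$. Therefore
\[
Z^{A,1}_uZ^{A,\eta}_v\le\eta^{-2}Z^{A,1}_vZ^{A,\eta}_u .
\]
By (a), $Z^{A,1}_u/Z^{A,1}_v\le2\eta^{-2}Z^A_u/Z^A_v$, and (b) follows.
\end{proof}

Part (b) says that each new hub at most cubes the quantity $8m^{3/2}R_A$. By
Proposition~\ref{prop:reduction}, this quantity is initially at most
$128m^2K^2$. Hence part (a) applies whenever
\begin{equation}\label{eq:etastar}
|A|\le3\qquad\text{and}\qquad\eta\le\eta_*:=(128m^2K^2)^{-27}.
\end{equation}
We will arrange the recursion so that no subproblem sees more than three earlier
hubs.

\subsection{Pieces}

A \emph{piece} is a nonempty connected set $Q$ of nodes. Its \emph{boundary}
$\Gamma(Q)$ is the set of nodes outside $Q$ that are adjacent to $Q$. Starting
from the whole tree, we split each piece at a node $x(Q)\in Q$ by the following
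standard rule.
\begin{itemize}
\item If $|\Gamma(Q)|\le2$, then $x(Q)$ is a centroid of $Q$.
\item If $|\Gamma(Q)|=3$, then $x(Q)$ is the node common to the three paths
between the boundary nodes.
\end{itemize}
The \emph{children} of $Q$ are the components of $Q\setminus\{x(Q)\}$. In the
first case, each child has at most $|Q|/2$ nodes and at most three boundary
nodes. In the second case, each child has at most two boundary nodes. So every
piece that arises has $|\Gamma(Q)|\le3$, and the recursion has depth
$O(\log m)$. It can be computed in \NC{}.

Let $E_Q$ be the union of the sets $E_f$ over the links $f$ that touch $Q$. Call
$F\subseteq E_Q$ \emph{admissible} if
\[
|F\cap E_f|\equiv|F_0\cap E_f|\pmod 2
\qquad\text{for every link $f$ touching $Q$.}
\]
A \emph{defect} of $F$ is a vertex in a bag of $Q$ whose degrees in $F$ and in
$F_0$ have different parities.

\begin{definition}
The distribution $\mu_Q$ is proportional to $w(F)$ on admissible sets
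$F\subseteq E_Q$ without defects. For $0<\eta\le1$, the distribution
$\mu_{Q,\eta}$ is proportional to $w(F)\,\eta^{\#\text{defects}}$ on admissible
sets whose defects all lie in $V_{x(Q)}$. For a link $f$, the distribution
$\mu_f$ is proportional to $w(F)$ on sets $F\subseteq E_f$ with
$|F|\equiv|F_0\cap E_f|\pmod 2$.
\end{definition}

Each of these supports contains the corresponding restriction of $F_0$.

\begin{proposition}\label{prop:pieces}
The distribution $\mu_{\cT}$ is the $T$-join distribution of $H$. Moreover, the
following hold for every piece $Q$ of the recursion, with $x=x(Q)$.
\begin{enumerate}
\item[(a)] $\mu_{Q,1}$ is the product of $\mu_{Q'}$ over the children $Q'$ of
$Q$ and of $\mu_f$ over the links $f$ from $x$ to $\Gamma(Q)$.
\item[(b)] If $\eta\le\eta_*$, a sample of $\mu_{Q,\eta}$ has no defect with
probability at least $1/2$. Conditioned on this event, it follows $\mu_Q$.
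\item[(c)] Form a graph $H_Q$ from $E_Q$ by contracting each boundary bag to one
vertex and adding a hub of strength $\eta$ at $x$. Let
$T_Q=\partial(F_0\cap E_Q)$ in this graph. Adding to $F$ the hub edges at its
defects identifies $\mu_{Q,\eta}$ with the $T_Q$-join distribution of $H_Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a link \emph{wrong} for $F$ if its parity condition fails. The number of
defects in a bag has the same parity as the number of wrong links at its node.
The wrong links form a forest, and a forest in which all degrees are even has no
edges. Hence a set $F\subseteq E(H)$ is admissible for $\cT$ if and only if
every bag has an even number of defects. In particular all $T$-joins are
admissible, which proves the first claim.

The same argument on the tree $Q\cup\Gamma(Q)$ proves (c). The parity
constraints at the contracted vertices say that the boundary links are not
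wrong. The remaining constraints say that the defects are exactly the endpoints
in $V_x$ of the chosen hub edges, and that their number is even.

For (a), note that the listed sets $E_{Q'}$ and $E_f$ partition $E_Q$. When
$\eta=1$, the vertices of $V_x$ impose no constraint and contribute no factor.
Each remaining constraint belongs to exactly one factor of the product.

For (b), let $A=\Gamma(Q)$ and consider a random $T$-join of $H^A$ with an
additional hub of strength $\eta$ at $x$. It is determined by its restriction
$F$ to $E(H)$. By the first paragraph, the possible restrictions are the sets
admissible for $\cT$ whose defects lie in the bags of $A\cup\{x\}$. The weight
of the join is $w(F)$ times a factor $\eta$ for each defect in $V_x$.

Vertices in the bags of $A$ are unconstrained in this description. So every
constraint and every factor involves only edges in $E_Q$ or only edges outside
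$E_Q$. It follows that $F\cap E_Q$ has distribution $\mu_{Q,\eta}$. The
probability that $V_x$ has no defect is $Z^A_r/Z^{A,\eta}_r$, which is at least
$1/2$ by Lemma~\ref{lem:hub}(a) and \eqref{eq:etastar}. The statement about
conditioning is immediate from the definitions.
\end{proof}

\section{Parallel Sampling}
\label{sec:sampling}

By Proposition~\ref{prop:pieces}, samples for the children of $Q$ give a sample
of $\mu_{Q,1}$, and samples of $\mu_{Q,\eta_*}$ give a sample of $\mu_Q$. It
remains to move from strength $1$ to strength $\eta_*$.

\subsection{The Crossover}

Consider a graph with a distinguished vertex $z$, in which all other vertices
have degree at most three. Let $B$ be a vertex set for which a $B$-join exists.
Let $\mu$ be the $B$-join distribution. Let $\mu'$ be the $B$-join distribution
after the weights of all edges at $z$ are multiplied by $\kappa>1$.

If $X$ and $Y$ are $B$-joins, then every vertex other than $z$ has degree $0$ or
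$2$ in $X\sd Y$. So $X\sd Y$ splits uniquely into cycles that can meet only at
$z$. We call them \emph{strands}. \emph{Swapping} a strand $C$ replaces $(X,Y)$
by $(X\sd C,Y\sd C)$. This leaves the strands unchanged and multiplies
$\mu(X)\mu'(Y)$ by
\[
q_C=\kappa^{\deg_{X\cap C}(z)-\deg_{Y\cap C}(z)}\in[\kappa^{-2},\kappa^2].
\]

\begin{algorithm}[ht]
\caption{\texttt{Crossover}$(X,Y)$}\label{alg:crossover}
Find the strands of $X\sd Y$\;
\For{each strand $C$ \textup{\textbf{in parallel}}}{
  Swap $C$ with probability $q_C/(1+q_C)$, independently of the other strands\;
}
\Return{the first member of the resulting pair}\;
\end{algorithm}

The following theorem is proved in Section~\ref{sec:contraction}.

\begin{theorem}\label{thm:crossover}
There is an absolute rational constant $\kappa>1$ with the following property.
Let $X\sim\nu$ and $Y\sim\nu'$ be independent $B$-joins with arbitrary
distributions, and let $\nu^*$ be the distribution of
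\textup{\texttt{Crossover}}$(X,Y)$. Then
\[
\KL{\nu^*}{\mu}\le\frac34\bigl(\KL{\nu}{\mu}+\KL{\nu'}{\mu'}\bigr).
\]
\end{theorem}

We apply it to $\mu=\mu_{Q,\eta}$ and $\mu'=\mu_{Q,\kappa\eta}$ through
Proposition~\ref{prop:pieces}(c), with $z$ the hub of $H_Q$. To meet the degree
condition, replace each other vertex of degree $d>3$ by a path on $d$ vertices
with edges of weight $1$. Each new vertex receives one of the old edges, and the
first one inherits membership in $T_Q$. Every join extends to the new graph in
exactly one way, with the same weight. The extension is computed by prefix
parities and the strands by connected components, so a crossover takes
polylogarithmic time on $\poly(m)$ processors.

\subsection{The Recursive Sampler}

Let $k=\lceil\log_\kappa(1/\eta_*)\rceil=O(\log(mK))$. The ladder of a piece $Q$
consists of the distributions
\[
\pi_{Q,i}=\mu_{Q,\kappa^{-i}}\quad(0\le i\le k),\qquad \pi_{Q,k+1}=\mu_Q .
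\]
Algorithm~\ref{alg:sample} spends $t$ rounds approximating $\pi_{Q,i}$. All
recursive calls run in parallel and use independent randomness.

\begin{algorithm}[ht]
\caption{\texttt{Sample}$(Q,i,t)$}\label{alg:sample}
\If{$t=0$}{\Return{$F_0\cap E_Q$}\;}
\If{$i=0$}{
  For each child $Q'$ of $Q$, call \texttt{Sample}$(Q',k+1,t-1)$\;
  For each link $f$ from $x(Q)$ to $\Gamma(Q)$, draw a sample of $\mu_f$\;
  \Return{the union of these sets}\;
}
$X\gets$ \texttt{Sample}$(Q,i,t-1)$ and $Y\gets$ \texttt{Sample}$(Q,i-1,t-1)$\;
\eIf{$i\le k$}{
  \Return{\textup{\texttt{Crossover}}$(X,Y)$}\;
}{
  \Return{$Y$ if it has no defect, and $X$ otherwise}\;
}
\end{algorithm}

To draw from $\mu_f$, place the edges of $E_f$ at the leaves of a balanced
binary tree. Compute, from the bottom up, the total weight of the even and of
the odd subsets below each tree node. Then choose the parities from the top down
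with the corresponding conditional probabilities. This takes polylogarithmic
time.

\begin{lemma}\label{lem:convergence}
For some $t=O(\log m\,\log(mK)+\log(1/\epsilon))$, the output of
\textup{\texttt{Sample}}$(\cT,k+1,t)$ is within total variation distance
$\epsilon$ of the $T$-join distribution.
\end{lemma}

\begin{proof}
By induction, \texttt{Sample}$(Q,i,t)$ always returns a set in the support of
$\pi_{Q,i}$. Let $D_t(Q,i)$ be the relative entropy of its output with respect
to $\pi_{Q,i}$. Every set in the support has probability at least
$(16\kappa^k)^{-m}$. Hence
\[
D_t(Q,i)\le D_{\max}:=m\log(16\kappa^k).
\]
For $t\ge0$ we claim that
\begin{align}
D_{t+1}(Q,0)&=\textstyle\sum_{Q'}D_t(Q',k+1),\label{eq:rec0}\\
D_{t+1}(Q,i)&\le\tfrac34D_t(Q,i)+\tfrac34D_t(Q,i-1)\qquad(1\le i\le k),
\label{eq:rec1}\\
D_{t+1}(Q,k+1)&\le\tfrac34D_t(Q,k+1)+D_{\max}\,D_t(Q,k),\label{eq:rec2}
\end{align}
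where $Q'$ ranges over the children of $Q$. Equation \eqref{eq:rec0} follows
from Proposition~\ref{prop:pieces}(a), and \eqref{eq:rec1} is
Theorem~\ref{thm:crossover}.

For \eqref{eq:rec2}, write $D_X=D_t(Q,k+1)$ and $D_Y=D_t(Q,k)$, and let $p$ be
the probability that $Y$ has a defect. With probability $p$ the output is $X$.
Otherwise it is $Y$ conditioned on having no defect. By convexity, the chain
rule and Proposition~\ref{prop:pieces}(b), the relative entropy of the output is
at most $pD_X+D_Y$. The same proposition and Pinsker's inequality give
\[
p\le\tfrac12+\sqrt{D_Y/2}\le\tfrac34+\tfrac12D_Y .
\]
Since $D_X\le D_{\max}$ and $D_{\max}\ge2$, inequality \eqref{eq:rec2} follows.

Define constants, starting from the smallest pieces, by
\begin{align*}
C(Q,0)&=D_{\max}+2\textstyle\sum_{Q'}C(Q',k+1),\\
C(Q,i)&=6\,C(Q,i-1)\qquad(1\le i\le k),\\
C(Q,k+1)&=8D_{\max}\,C(Q,k).
\end{align*}
All of them are at least $D_{\max}$. Induction on $t$, using
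\eqref{eq:rec0}--\eqref{eq:rec2}, gives
\[
D_t(Q,i)\le C(Q,i)\,(7/8)^t .
\]
The recursion on pieces has depth $O(\log m)$, and a piece has at most $m$
children. Hence
\[
C(\cT,k+1)\le(mD_{\max}6^k)^{O(\log m)}=(mK)^{O(\log m)}.
\]
For the stated $t$ we get $D_t(\cT,k+1)\le2\epsilon^2$, and Pinsker's inequality
finishes the proof.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Build the layered instance, for which $m=\poly(N)$, and compute its bags and
pieces. Run $l=\lceil\log_2(4/\epsilon)\rceil$ independent copies of the sampler
from Lemma~\ref{lem:convergence}, each with accuracy $\epsilon/(4l)$. Output the
first result that is a perfect matching of $G$, and report failure if there is
none. By Proposition~\ref{prop:reduction}, the total variation error is at most
$\epsilon/4+2^{-l}\le\epsilon/2$.

The tree of recursive calls has depth at most $t$ and does not depend on the
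random choices. The children of a piece are disjoint, so the sum of $|Q|$ over
the calls at a given depth at most doubles from one depth to the next. Each copy
therefore makes $O(2^tm)$ calls. Apart from its recursive calls, each call takes
polylogarithmic time on polynomially many processors. Evaluating the calls level
by level gives the stated bounds.

Finally, the algorithm flips at most $l\,2^t\poly(m)$ biased coins. Rounding
their biases to $O(t+\log(m/\epsilon))$ binary digits lets us use fair random
bits and adds at most $\epsilon/2$ to the error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
All the graphs $G-u-v$ are planar. So Theorem~\ref{thm:fkt} computes every
$\rho_v$ exactly in \NC{}, and Theorem~\ref{thm:general} applies with $K=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Clearly (iii) implies (i). Assume (i). Estimate $\PM(G)$ and all $\PM(G-u-v)$ in
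parallel, taking medians so that all estimates are valid with probability at
least $1-\epsilon/2$. Round the resulting estimates of $\rho_v$ to powers of two
in the range $2^{\pm\poly(N)}$, which contains the true values.
Theorem~\ref{thm:general} with $K=2^{\polylog N}$ gives (ii).

That (ii) implies (iii) is standard non-adaptive annealing; see \cite{HKLYZ26}
for efficient versions. Use the \RNC{} algorithm of \cite{MVV87} to find a
perfect matching $M_0$, and return zero if none is found. Let $n=|V(G)|$. Let
$W_j$ be the total weight of the perfect matchings after each edge outside $M_0$
has its weight multiplied by $(1-1/n)^j$. For some
$J=\poly(N,\log(1/\epsilon))$ we have $w(M_0)\le W_J\le(1+\epsilon/3)w(M_0)$.
The ratio $W_{j+1}/W_j$ is the mean of $(1-1/n)^{|M\setminus M_0|}\in[1/2,1]$
under the $j$th matching distribution. We estimate all these ratios in parallel,
to relative error $\epsilon/(10J)$, from $\poly(J/\epsilon)$ samples of inverse
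polynomial accuracy. Dividing $w(M_0)$ by their product approximates
$W_0=\PM(G)$ as required.
\end{proof}

\section{Entropy Contraction}
\label{sec:contraction}

It remains to prove Theorem~\ref{thm:crossover}. If $\kappa$ were $1$, the two
joins produced by a crossover would have the same distribution, and each would
carry at most half of the total relative entropy. For $\kappa>1$ the two joins
can look very different. But any single strand is almost equally likely to be
assigned either way. We therefore reveal the pair one strand at a time, and show
that within each strand a constant fraction of the relative entropy is charged
to the second join.

\subsection{A Change of Measure}

Let $P$ and $L$ be distributions on the leaves of a finite rooted tree, where
$L$ vanishes wherever $P$ does. For a tree node $s$, let $P(s)$ be the
probability of the leaves below $s$, and let $P_s$ be the conditional
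distribution on the children of $s$. Define $L(s)$ and $L_s$ in the same way.
For an internal node $s$, put
\[
e(s)=L(s)\,\KL{L_s}{P_s},
\]
with $e(s)=0$ if $L(s)=0$. By the chain rule, $\sum_se(s)=\KL{L}{P}$. The next
lemma says that a small common reweighting cannot move much of this sum from one
set of nodes to another. The bound does not depend on the depth of the tree.

\begin{lemma}\label{lem:stability}
There is an absolute constant $\delta>0$ with the following property. Let $q$ be
a function on the leaves with $|q-1|\le\delta$, such that $P'=qP$ and $L'=qL$
are also probability distributions. Define $e'(s)$ from $P'$ and $L'$. Then
every set $S$ of internal nodes satisfies
\[
\sum_{s\in S}e(s)\le\frac52\sum_{s\in S}e'(s)+\frac18\KL{L}{P}.
\]
\end{lemma}

\begin{proof}
Write $D=\KL{L}{P}$, assume $\delta\le1/10$, and delete the nodes with $P(s)=0$.
All implicit constants below are absolute. Put
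\[
p(s)=\frac{P'(s)}{P(s)},\qquad \ell(s)=\frac{L'(s)}{L(s)},\qquad
\xi(s)=\ell(s)-p(s),
\]
where the last two are defined when $L(s)>0$. Both $p(s)$ and $\ell(s)$ are
averages of $q$. So they lie in $[1-\delta,1+\delta]$, and $|\xi|\le2\delta$.
Moreover, $\xi$ vanishes at the root and at the leaves.

Let $s_0,s_1,\dots$ be the path from the root to a leaf drawn from $L$, kept
constant after it reaches the leaf. Write $p_i=p(s_i)$ and
$\Delta p_i=p_{i+1}-p_i$, and likewise for other functions. Let $\E_i$ denote
expectation given $s_i$. The process $\ell_i$ is a martingale. So if
$b_i=\E_i\Delta p_i$, then $\E_i\Delta\xi_i=-b_i$. Define
\[
U=\E\sum_i(\Delta\xi_i)^2,\qquad
W=\E\sum_i\xi_i^2(\Delta\ell_i)^2,\qquad
J=\E\sum_i|\xi_ib_i| .
\]

\medskip\noindent\emph{Step 1: $U$ and $W$ are controlled by $J$.}
Since $\xi$ starts and ends at zero,
$\sum_i\bigl(2\xi_i\Delta\xi_i+(\Delta\xi_i)^2\bigr)=0$. Taking expectations
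gives
\begin{equation}\label{eq:U}
U\le2J .
\end{equation}
The process $\zeta_i=\xi_i(\ell_i-1)$ also starts and ends at zero. Its
increments satisfy
\[
\Delta\zeta_i=\xi_i\Delta\ell_i+(\ell_{i+1}-1)\Delta\xi_i,\qquad
\E_i\Delta\zeta_i=\E_i[\Delta\ell_i\Delta\xi_i]-(\ell_i-1)b_i .
\]
The same telescoping, the bound $|\zeta_i|\le\delta|\xi_i|$ and Cauchy--Schwarz
give
\[
\E\sum_i(\Delta\zeta_i)^2=-2\,\E\sum_i\zeta_i\,\E_i\Delta\zeta_i
\le2\delta\sqrt{UW}+2\delta^2J .
\]
Also $\xi_i^2(\Delta\ell_i)^2\le2(\Delta\zeta_i)^2+2\delta^2(\Delta\xi_i)^2$.
Therefore
\[
W\le4\delta\sqrt{UW}+4\delta^2J+2\delta^2U
\le\tfrac12W+10\delta^2U+4\delta^2J .
\]
With \eqref{eq:U}, this yields
\begin{equation}\label{eq:W}
W\le48\delta^2J .
\end{equation}

\medskip\noindent\emph{Step 2: $J$ is small.}
Let $d_i=\KL{L_{s_i}}{P_{s_i}}$, with $d_i=0$ at a leaf. Then $\E\sum_id_i=D$.
At an internal node $s=s_i$, the increment of $p$ has mean zero under $P_s$, so
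\[
b_i=\sum_{u\text{ child of }s}\bigl(L_s(u)-P_s(u)\bigr)\bigl(p(u)-p(s)\bigr).
\]
We use the identity
\begin{equation}\label{eq:sqrt}
a-c=2\sqrt a(\sqrt a-\sqrt c)-(\sqrt a-\sqrt c)^2
\end{equation}
with $a=L_s(u)$ and $c=P_s(u)$. By \eqref{eq:phi},
$\sum_u\bigl(\sqrt{L_s(u)}-\sqrt{P_s(u)}\bigr)^2\le d_i$. Hence
\[
|b_i|\le2\sqrt{d_i\,\E_i(\Delta p_i)^2}+2\delta d_i .
\]
Multiply by $|\xi_i|$, sum over $i$, and apply Cauchy--Schwarz. Since
$\Delta p_i=\Delta\ell_i-\Delta\xi_i$, we obtain
\[
J\le2\sqrt D\,\bigl(\sqrt W+2\delta\sqrt U\bigr)+4\delta^2D
\le20\delta\sqrt{DJ}+4\delta^2D\le\tfrac12J+204\delta^2D ,
\]
where the middle inequality uses \eqref{eq:U} and \eqref{eq:W}. Thus
$J\le408\delta^2D$, and
\begin{equation}\label{eq:UW}
U+W=O(\delta^2)D .
\end{equation}

\medskip\noindent\emph{Step 3: comparison at one node.}
For $a\ge0$ and $0<\gamma\le2$ we have
\begin{equation}\label{eq:phiscale}
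\Phi(\gamma a)=\gamma\Phi(a)+a\Phi(\gamma)+(\gamma-1)(a-1)
\le2\Phi(a)+2a(\gamma-1)^2 .
\end{equation}
For the inequality, \eqref{eq:sqrt} with $c=1$ gives
$(\gamma-1)(a-1)\le a(\gamma-1)^2+(2-\gamma)(\sqrt a-1)^2$, and we then apply
both bounds in \eqref{eq:phi}.

Fix an internal node $s$ with $L(s)>0$. For each child $u$, let
$g(u)=L_s(u)/P_s(u)$ and $g'(u)=L'_s(u)/P'_s(u)$. If $L(u)=0$, both vanish and
we set $\gamma(u)=1$. Otherwise $g(u)=\gamma(u)g'(u)$, where
\[
\gamma(u)=\frac{p(u)\ell(s)}{p(s)\ell(u)}
=1+\frac{\xi(s)\bigl(\ell(u)-\ell(s)\bigr)-\ell(s)\bigl(\xi(u)-\xi(s)\bigr)}
{p(s)\ell(u)}\in[\tfrac12,2].
\]
By \eqref{eq:phiscale},
\[
e(s)=L(s)\sum_uP_s(u)\Phi(g(u))
\le2L(s)\sum_uP_s(u)\Phi(g'(u))+2\sum_uL(u)\frac{(\gamma(u)-1)^2}{\gamma(u)} .
\]
Since $L(s)P_s(u)\le(1+O(\delta))L'(s)P'_s(u)$ and $\Phi\ge0$, the first term is
at most $(2+O(\delta))e'(s)$. By the formula for $\gamma$, the second terms sum
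over all nodes to $O(U+W)$. Now \eqref{eq:UW} gives
\[
\sum_{s\in S}e(s)\le(2+O(\delta))\sum_{s\in S}e'(s)+O(\delta^2)D .
\]
The lemma follows when $\delta$ is a small enough constant.
\end{proof}

\subsection{Revealing the Strands}

\begin{proof}[Proof of Theorem~\ref{thm:crossover}]
Choose a rational $\kappa>1$ with $\kappa^2\le1+\delta$, where $\delta$ is from
Lemma~\ref{lem:stability}. Let $\Pi=\mu\otimes\mu'$, and let $\Lambda$ be the
distribution of the \emph{pair} at the end of Algorithm~\ref{alg:crossover}. The
algorithm resamples the pair from $\Pi$ conditioned on its class under swaps of
strands. This has two consequences. First, by data processing,
\begin{equation}\label{eq:dpi}
\KL{\Lambda}{\Pi}\le\KL{\nu}{\mu}+\KL{\nu'}{\mu'} .
\end{equation}
Second, the ratio $\Lambda/\Pi$ does not change when a strand is swapped.

\medskip\noindent\emph{The revealing process.}
We reveal a pair $(X,Y)$ of joins in phases, using a fixed order on the edges.
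To \emph{read} an edge is to learn, in two separate steps, whether it lies in
$X$ and whether it lies in $Y$. Each phase begins with a fair coin, which
decides which of the two steps comes first for every edge read in that phase.

The phase then reads the first unread edge. It continues as long as some unread
edge shares a vertex other than $z$ with an edge that this phase has found in
$X\sd Y$, and it always reads the first such edge. By induction, each phase
finds either no edge of $X\sd Y$ or exactly one whole strand. Phases are
repeated until all edges have been read.

Run this process on a pair drawn from $\Lambda$. Define the \emph{cost} of a
step to be the relative entropy between the conditional distributions of its
outcome, given the past, under $\Lambda$ and under $\Pi$. Coin tosses cost
nothing. Let $I_X$ and $I_Y$ be the expected total costs of the steps that query
$X$ and $Y$. By the chain rule,
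\begin{equation}\label{eq:chain}
I_X+I_Y=\KL{\Lambda}{\Pi}.
\end{equation}

\medskip\noindent\emph{The output has relative entropy at most $I_X$.}
Along every run,
\[
\log\frac{\nu^*(X)}{\mu(X)}
=\sum_{\text{queries to }X}\log\frac{\nu^*(\text{answer}\mid\alpha)}
{\mu(\text{answer}\mid\alpha)},
\]
where $\alpha$ is the partial assignment to $X$ known before the query. Since
$\Pi$ is a product, $\mu(\cdot\mid\alpha)$ is the distribution of the answer
under $\Pi$ given the entire past. Let $\chi$ be its distribution under
$\Lambda$ given the entire past. The conditional expectation of the summand is
\[
\KL{\chi}{\mu(\cdot\mid\alpha)}-\KL{\chi}{\nu^*(\cdot\mid\alpha)},
\]
which is at most the cost of the step. Hence
\begin{equation}\label{eq:IX}
\KL{\nu^*}{\mu}\le I_X .
\end{equation}

\medskip\noindent\emph{Each phase charges a quarter of its cost to $Y$.}
Fix a history before a phase that has positive probability under $\Lambda$. The
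\emph{record} of the phase is its coin followed by its sequence of answers.
Records are the leaves of a finite tree. The root is the coin toss, and every
other internal node is a query to $X$ or a query to $Y$. Let $P$ and $L$ be the
distributions of the record, given the history, under $\Pi$ and under $\Lambda$.

The next edge to be read depends only on which of the edges already read lie in
$X\sd Y$. So reversing the coin while keeping the sequence of answers is an
automorphism $\sigma$ of the tree. It exchanges queries to $X$ with queries
to $Y$.

Let $\omega$ be a possible record that finds a strand $C$. Swapping $C$ is a
bijection from the pairs consistent with the history and $\omega$ to those
consistent with the history and $\sigma\omega$. Indeed, $C$ contains no edge
read before this phase, and $X$ and $Y$ agree on the other edges read in this
phase. The swap multiplies $\Pi$ by $q(\omega):=q_C$, which is determined by
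$\omega$. It multiplies $\Lambda$ by the same number, because $\Lambda/\Pi$ is
unchanged. For a record that finds no strand, or is impossible, set
$q(\omega)=1$. Then
\[
P\circ\sigma=qP,\qquad L\circ\sigma=qL,\qquad |q-1|\le\delta .
\]

Apply Lemma~\ref{lem:stability} with $P'=P\circ\sigma$ and $L'=L\circ\sigma$,
taking $S$ to be the queries to $X$. Here $e'(s)=e(\sigma s)$. So if $c_X$ and
$c_Y$ are the expected costs of the two kinds of queries in this phase, then
\[
c_X\le\tfrac52c_Y+\tfrac18(c_X+c_Y),
\qquad\text{that is,}\qquad c_X\le\tfrac34(c_X+c_Y).
\]
Averaging over histories and summing over phases gives
$I_X\le\frac34(I_X+I_Y)$. Together with \eqref{eq:dpi}, \eqref{eq:chain} and
\eqref{eq:IX}, this proves the theorem.
\end{proof}

\section{Discussion and Open Problems}
\label{sec:discussion}

We have given a polylogarithmic-time sampler for the perfect matchings of any
weighted planar graph. Its number of processors is quasi-polynomial because each
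of the $O(\log N)$ levels of separators multiplies the number of samples by a
polynomial.

Algorithm~\ref{alg:sample} is called with only polynomially many distinct
arguments. It is tempting to store polynomially many answers for each and reuse
them, as in the caching trick of \cite{AHSS21}. However, one output depends on
quasi-polynomially many calls. Stored answers would necessarily be used more
than once, and we do not know how to control the resulting dependence.

\begin{question}
Can the perfect matchings of every planar graph be sampled in \RNC{}?
\end{question}

For general graphs, Corollary~\ref{cor:equiv} turns the weighted \QRNC{} form of
the question in \cite{MVV87} into a question about very rough counting.

\begin{question}
Can $\PM(G)$ be approximated within a factor $2^{\polylog N}$ in \QRNC{} for
every weighted graph $G$?
\end{question}

Finally, our running time grows with $\log(1/\epsilon)$, whereas planar counting
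is exact. We do not know whether the matching distribution of every planar graph
can be sampled exactly in expected polylogarithmic time with quasi-polynomial
work.

\end{document}
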